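\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ua}{\underline{a}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem.}[section]
\newtheorem{remark}[theorem]{Remark.}
\newtheorem{lemma}[theorem]{Lemma.}
\newtheorem{proposition}[theorem]{Proposition.}
\newtheorem{corollary}[theorem]{Corollary.}

\newenvironment{proof}{{\em Proof:\ }}{\hfill
 \rule{2mm}{2mm}\par\vspace{2ex}}

\begin{document}

\title{Loss of noetherianity under base field extension for finitely presented algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a field, $q\in k^\times$ an element of infinite order and
$A_q(k)$ the $k$-algebra with invertible generators $x,y,t$ and relations
$$xy=qyx,\qquad ty=yt,\qquad tx=(1-y)xt^2.$$
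We give a necessary and sufficient condition for $A_q(k)$ to be
noetherian. We deduce that over every number field, and over every
function field of any characteristic, there is a finitely presented
simple noetherian domain $A$ such that $A\otimes_k\overline{k}$ is
neither left nor right noetherian. This answers in the negative the
problem of extension of the base field for finitely presented noetherian
algebras.
\end{abstract}

\section*{Introduction}

An algebra $A$ over a field $k$ is called {\em stably noetherian} if
$A\otimes_kK$ is noetherian for every field extension $K$ of $k$. Whether
a finitely generated noetherian algebra must be stably noetherian is one
of the test problems collected by Goodearl and Warfield (\cite{GW},
Appendix). Resco and Small \cite{RS} found a counterexample over an
imperfect field of positive characteristic. Their algebra is not finitely
presented and, to our knowledge, the problem has remained open for
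finitely presented algebras, in every characteristic.

The answer is known to be positive for locally finite
$\mathbb{N}$-graded algebras over an algebraically closed field (de Jong,
see \cite{ASZ}, \S 5), for countably generated algebras over an
uncountable algebraically closed field (Bell \cite{Bell}), and for
several classes of algebras of polynomial growth (Rogalski \cite{Ro3}).
Rogalski has also constructed finitely presented noetherian algebras
whose tensor product with a commutative noetherian ring \cite{Ro1}, or
with another such algebra \cite{Ro2}, is not noetherian. In those
examples the second factor is not a field.

Our main result is that finitely presented noetherian algebras need not
be stably noetherian (see theorem \ref{main}). For instance,
$$A=\Q\langle x^{\pm1},y^{\pm1},t^{\pm1}\rangle\big/
\big(xy-2yx,\ \ ty-yt,\ \ tx-(1-y)xt^2\big)$$
is left and right noetherian, while $A\otimes_\Q\overline{\Q}$ and
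$A\otimes_\Q\C$ are neither. We obtain such an algebra over every number
field and over every finitely generated transcendental extension of an
arbitrary field, hence over every infinite finitely generated field. It
is a central simple domain of finite global dimension (corollary
\ref{simple}). Some restriction on the base field is necessary (remark
\ref{limits}).

The method comes from the study of $B\otimes_kk(t)_{per}$, for $B$
commutative, by Fern\'andez-Lebr\'on and Narv\'aez-Macarro \cite{FN}.
They follow each prime ideal along the tower $t_n=t_{n+1}^p$ and show that
it is extended from a finite level, unless a residue field of $B$
contains a transcendental element together with all its $p^n$-th roots.
Cohen's theorem then gives a criterion for noetherianity. We apply this
idea to twisted towers $t_n=a_nt_{n+1}^2$; lemma \ref{extended},
proposition \ref{not-noet} and theorem \ref{criterion} are modelled on
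3.3--3.6 of their paper. The new point is that the twist $a_n=1-q^ny$
removes the obstruction from all residue fields at once, and still allows
an automorphism which shifts the tower. Adjoining this automorphism turns
the infinitely many equations of the tower into conjugates of a single
one.

Two other antecedents should be mentioned. Our tower is an instance of
Jordan's extension of an injective endomorphism to an automorphism
\cite{Jo}. Its union is graded by $\Z[\frac12]$, and noetherian graded
rings which are not finitely generated over their part of degree zero go
back to Goto and Yamagishi \cite{GY}.

\section{Preliminaries and notations}\label{prelim}

Rings are associative and have a unit element, and {\em noetherian} means
left and right noetherian. A $k$-algebra is {\em finitely presented} if
it is the quotient of a free associative algebra on finitely many
generators by a finitely generated two-sided ideal. We write $B^\times$
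for the group of units of a ring $B$, $Qt(B)$ for the field of fractions
of a commutative domain $B$, $\overline K$ for an algebraic closure of a
field $K$, and $\Z_2$ for the ring of $2$-adic integers.

Let $B$ be a commutative ring and $\ua=(a_n)_{n\geq0}$ a sequence in
$B^\times$. We consider the Laurent polynomial rings
$B_{[n]}=B[t_n,t_n^{-1}]$, and we embed $B_{[n]}$ in $B_{[n+1]}$, as a
$B$-algebra, by
$$t_n=a_nt_{n+1}^2.$$
We put
$$B\{\ua\}=\bigcup_{n\geq0}B_{[n]},\qquad
b_n=\prod_{j=0}^{n-1}a_j^{2^j},$$
so that $t_0=b_nt_n^{2^n}$. The images of $\ua$, $a_n$ and $b_n$ in a
$B$-algebra are denoted by the same letters. These facts follow from the
definition:
\begin{enumerate}
\item $B_{[n+1]}$ is a free $B_{[n]}$-module with basis $1,t_{n+1}$.
\item $IB\{\ua\}\cap B=I$ for every ideal $I$ of $B$.
\item $B'\otimes_BB\{\ua\}=B'\{\ua\}$ for every commutative $B$-algebra
$B'$.
\item If $B$ is a domain, then so is $B\{\ua\}$, and its units are the
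elements $bt_n^j$ with $b\in B^\times$, $n\geq0$, $j\in\Z$.
\end{enumerate}

For a prime ideal $P$ of $B\{\ua\}$ we write $P_{[n]}=P\cap B_{[n]}$.

\begin{lemma}\label{extended}
Let $P$ be a prime ideal of $B\{\ua\}$ and let $L_n=Qt(B_{[n]}/P_{[n]})$.
If $[L_{n+1}:L_n]=2$, then $P_{[n+1]}=P_{[n]}B_{[n+1]}$.
\end{lemma}

\begin{proof}
The ring $D=B_{[n+1]}/P_{[n]}B_{[n+1]}$ is free of rank $2$ over the
domain $B_{[n]}/P_{[n]}$. Hence it embeds in the two-dimensional
$L_n$-algebra $L_n\otimes_{B_{[n]}}D$. The natural map from this algebra
to $L_{n+1}$ is onto, because $L_{n+1}$ is generated over $L_n$ by the
image of $t_{n+1}$, which is algebraic. By hypothesis the dimensions
agree, so this map is bijective. Thus $D\to L_{n+1}$ is injective, which
is the assertion.
\end{proof}

Let $K$ be a field and $\ua$ a sequence in $K^\times$. We say that $\ua$
is {\em torsion over $K$} if there are an integer $d\geq1$ and elements
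$c_n\in K^\times$ such that
\begin{equation}\label{torsion}
c_n=a_n^d\,c_{n+1}^2\qquad\mbox{for all }n\geq0.
\end{equation}

\begin{lemma}\label{tors}
Each of the following conditions implies that $\ua$ is torsion over $K$:
\begin{enumerate}
\item[(a)] $\ua$ is torsion over a finite extension $L$ of $K$.
\item[(b)] There are $d\geq1$ and $c\in K^\times$ such that
$c/b_n^d\in(K^\times)^{2^n}$ for all $n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) we apply the norm $N_{L/K}$ to (\ref{torsion}). This gives
equations of the same form in $K$, with $d[L:K]$ in place of $d$.

In case (b) the sets $E_n=\{z\in K^\times\mid c=b_n^dz^{2^n}\}$ are
finite and nonempty. Since $b_{n+1}=b_na_n^{2^n}$, the map
$z\mapsto a_n^dz^2$ sends $E_{n+1}$ to $E_n$. An inverse limit of
nonempty finite sets is nonempty, and any element $(c_n)$ of
$\varprojlim E_n$ satisfies (\ref{torsion}).
\end{proof}

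If $\sigma$ is an automorphism of a ring $R$, we denote by
$R[x^{\pm1};\sigma]=\bigoplus_{i\in\Z}Rx^i$ the skew Laurent ring, in
which $xr=\sigma(r)x$ for $r\in R$. It is a domain when $R$ is. We shall
need the following standard results (cf. \cite{MR}, 1.4.5, 1.8.5 and
7.5.3).

\begin{proposition}\label{skew}
Let $R$ be a commutative noetherian ring, $\sigma$ an automorphism of $R$
and $A=R[x^{\pm1};\sigma]$. Then:
\begin{enumerate}
\item $A$ is noetherian.
\item If $\sigma$ has infinite order and $0$ and $R$ are the only ideals
$I$ with $\sigma(I)=I$, then $A$ is simple.
\item The global dimension of $A$ exceeds that of $R$ by at most one.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{degree0}
Let $S$ be a ring graded by a group, with commutative component $S_0$ of
degree zero. If $S$ is left or right noetherian, then $S_0$ is
noetherian.
\end{lemma}

\begin{proof}
For every ideal $I$ of $S_0$ we have $SI\cap S_0=I=IS\cap S_0$.
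\end{proof}

\section{The sequence $1-q^n\gamma$ in a number field or a function field}
\label{arith}

In this section we show that the sequence $(1-q^n\gamma)_{n\geq0}$ is not
torsion in two situations (corollary \ref{generic} and proposition
\ref{closed}). They will correspond to the zero ideal and to the maximal
ideals of the base ring used for theorem \ref{main}.

For a discrete valuation $v:K^\times\to\Z$ of a field $K$ and a sequence
$\ua$ in $K^\times$, we define
$$s_v(\ua)=\sum_{n\geq0}2^nv(a_n)\in\Z_2.$$

\begin{lemma}\label{valuations}
Let $V$ be a set of discrete valuations of $K$ such that, for each
$z\in K^\times$, we have $v(z)=0$ for all but finitely many $v\in V$. If
$s_v(\ua)\neq0$ for infinitely many $v\in V$, then $\ua$ is not torsion
over $K$.
\end{lemma}

\begin{proof}
Equations (\ref{torsion}) give $c_0=b_n^dc_n^{2^n}$, and so
$$v(c_0)\equiv d\sum_{j<n}2^jv(a_j)\pmod{2^n}$$
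for all $n$. Therefore $v(c_0)=d\,s_v(\ua)$ in $\Z_2$. As $\Z_2$ has no
torsion, $v(c_0)$ would be nonzero for infinitely many $v\in V$.
\end{proof}

\begin{corollary}\label{generic}
Let $k$ be a field, $q\in k^\times$ an element of infinite order and $y$
an indeterminate. Then $\ua=(1-q^ny)_{n\geq0}$ is not torsion over
$k(y)$.
\end{corollary}

\begin{proof}
For $n\geq0$, let $v_n$ be the order of vanishing at $y=q^{-n}$. These
valuations are distinct and $s_{v_n}(\ua)=2^n$.
\end{proof}

For the rest of the section we are in one of two cases:
\begin{enumerate}
\item[(N)] $F=\Q$ and $q=2$.
\item[(F)] $F=k_0(q)$, where $k_0$ is any field and $q$ is transcendental
over $k_0$.
\end{enumerate}
We fix a finite extension $K$ of $F$, of degree $m$, and an element
$\gamma\in K^\times$ which is not in $q^\Z$. We put $a_n=1-q^n\gamma$,
which is nonzero.

Let $O$ be the integral closure in $K$ of $\Z$ (resp. of $k_0[q]$). It is
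a Dedekind domain, free of rank $m$ over $\Z$ (resp. over $k_0[q]$). Let
$V$ be the set of normalized valuations $v$ attached to the maximal
ideals $\fp_v$ of $O$. We put $w_v=\log_2\#(O/\fp_v)$ (resp.
$w_v=[O/\fp_v:k_0]$), so that $w_v\geq1$. Finally, let
$$V'=\{v\in V\mid v(q)=v(\gamma)=0\}.$$
The set $V\setminus V'$ is finite. For $v\in V'$ we have $v(a_n)\geq0$
for all $n$, and the identity $a_i-a_j=\gamma q^i(q^{j-i}-1)$ gives
\begin{equation}\label{gcd}
\min\{v(a_i),v(a_j)\}\leq v(q^{j-i}-1)\qquad(0\leq i<j).
\end{equation}

\begin{lemma}\label{size}
There is a constant $C$ such that, for all $n\geq0$,
$$\Big|\sum_{v\in V'}w_v\,v(a_n)-mn\Big|\leq C.$$
\end{lemma}

\begin{proof}
For $z\in K^\times$ let $\delta(z)=\log_2|N_{K/F}(z)|$ (resp.
$\delta(z)=\deg_qN_{K/F}(z)$). We have
$$\delta(z)=\sum_{v\in V}w_v\,v(z).$$
Indeed, both sides are homomorphisms on $K^\times$, and for nonzero
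$z\in O$ both are equal to $\log_2\#(O/zO)$ (resp. to
$\dim_{k_0}O/zO$).

Since $q\in F$, we have $N_{K/F}(a_n)=f(q^n)$, where
$f(T)=\det(1-T\gamma)\in F[T]$ and $\gamma$ acts on the $F$-vector space
$K$ by multiplication. The polynomial $f$ has degree $m$ because
$\gamma\neq0$. Hence $\delta(a_n)-mn$ is bounded.

It remains to see that $v(a_n)$ is bounded in $n$ for each
$v\in V\setminus V'$. If $v(q)>0$, then $v(a_n)=0$ for large $n$.
Otherwise $v(q)=0$ and $v(\gamma)\neq0$, and then
$v(a_n)=\min\{0,v(\gamma)\}$ for all $n$.
\end{proof}

The next lemma is an elementary variant of P\'olya's theorem on the prime
divisors of recurrent sequences \cite{Po}.

\begin{lemma}\label{infinite}
The set $W=\{v\in V'\mid v(a_n)>0\mbox{ for some }n\geq0\}$ is infinite.
\end{lemma}

\begin{proof}
Suppose that $W$ has $h<\infty$ elements. Choose $M\geq0$ with
$v(q^r-1)\leq M$ for all $v\in W$ and $1\leq r\leq h$. Consider $h+1$
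consecutive indices. By (\ref{gcd}), for each $v\in W$ at most one of
them satisfies $v(a_n)>M$. So one of them satisfies $v(a_n)\leq M$ for
all $v\in W$. Consequently
$$\sum_{v\in V'}w_v\,v(a_n)\leq M\sum_{v\in W}w_v$$
for infinitely many $n$, which contradicts lemma \ref{size}.
\end{proof}

\begin{proposition}\label{closed}
In both cases {\rm (N)} and {\rm (F)}, for every finite extension $K$ of
$F$ and every $\gamma\in K^\times\setminus q^\Z$, the sequence
$\ua=(1-q^n\gamma)_{n\geq0}$ is not torsion over $K$.
\end{proposition}

\begin{proof}
Let $v\in W$ and let $i=i(v)$ be the least index with $v(a_i)>0$. Suppose
that $v(a_j)>0$ for some $j>i$, and put $r=j-i$. By (\ref{gcd}),
$q^r\equiv1$ modulo $\fp_v$. If $r\leq i$, then $a_{i-r}$ and $a_i$ have
the same image in the residue field of $v$, against the minimality of
$i$. Hence $j\geq2i+1$, and therefore
$$s_v(\ua)\equiv2^iv(a_i)\pmod{2^{2i+1}}.$$

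The terms of the sum in lemma \ref{size} are nonnegative and $w_v\geq1$,
so $0<v(a_i)\leq mi+C$. Choose $i_0$ such that $mi+C<2^{i+1}$ for all
$i\geq i_0$. Then $s_v(\ua)\neq0$ whenever $i(v)\geq i_0$.

Only finitely many $v\in W$ have $i(v)<i_0$, since each of them is
positive on one of $a_0,\dots,a_{i_0-1}$. We conclude by lemmas
\ref{infinite} and \ref{valuations}.
\end{proof}

\section{Noetherianity of $A_q(k)\otimes_kK$}

We first decide when the commutative ring $B\{\ua\}$ of section
\ref{prelim} is noetherian. Then we adjoin the shift of the tower.

\begin{proposition}\label{stable}
Let $L$ be a field and $\ua$ a sequence in $L^\times$ which is not
torsion over $L$. Let $\tau_n\in\overline{L}^{\,\times}$, $n\geq0$,
satisfy $\tau_0\in L$ and $\tau_n=a_n\tau_{n+1}^2$. Then there is an
$n_0$ such that $[L(\tau_{n+1}):L(\tau_n)]=2$ for all $n\geq n_0$.
\end{proposition}

\begin{proof}
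Each extension $L(\tau_n)\subset L(\tau_{n+1})$ has degree $1$ or $2$.
Thus $[L(\tau_n):L]=2^{n-e_n}$, where $e_n$ is the number of extensions
of degree $1$ among the first $n$. Suppose that $e_n$ is unbounded.

Let $z_n\in L^\times$ be the norm of $\tau_n$ from $L(\tau_n)$ to $L$.
Taking norms in $\tau_n^{2^n}=\tau_0/b_n$, we obtain
$$z_n^{2^n}=(\tau_0/b_n)^{2^{n-e_n}}.$$
Hence $\tau_0/b_n\in\mu\cdot z_n^{2^{e_n}}$, where $\mu$ is the group of
roots of unity of $L$ whose order is a power of $2$.

Given $r\geq0$, choose $n$ with $e_n\geq r$. Then $n\geq r$ and
$b_n/b_r\in(L^\times)^{2^r}$. It follows that
$$\tau_0/b_r\in\mu\cdot(L^\times)^{2^r}\qquad\mbox{for all }r\geq0.$$
If $\mu$ is finite, let $d$ be its order. If $\mu$ is infinite, then
$\mu=\mu^2$, and we let $d=1$. In both cases
$\tau_0^d/b_r^d\in(L^\times)^{2^r}$ for all $r$. By lemma \ref{tors} (b),
$\ua$ is torsion over $L$, a contradiction.
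\end{proof}

\begin{proposition}\label{not-noet}
If $\ua$ is torsion over a field $K$, then $K\{\ua\}$ is not noetherian.
\end{proposition}

\begin{proof}
Take $d$ and $c_n$ as in (\ref{torsion}) and put $u_n=t_n^d/c_n$. Then
$u_n=u_{n+1}^2$, so
$$u_n-1=(u_{n+1}-1)(u_{n+1}+1).$$
In each $K_{[r]}$ with $r\geq n+1$, the element $u_{n+1}$ is a monomial
of positive degree. Hence $u_{n+1}-1$ is not zero and $u_{n+1}+1$ is not
a unit of the domain $K\{\ua\}$. The principal ideals $(u_n-1)$ therefore
form a strictly increasing chain.
\end{proof}

\begin{theorem}\label{criterion}
Let $B$ be a commutative ring and $\ua$ a sequence in $B^\times$. The
following are equivalent:
\begin{enumerate}
\item[(a)] $B$ is noetherian and there is no $\fp\in\Spec(B)$ such that
$\ua$ is torsion over $Qt(B/\fp)$.
\item[(b)] $B\{\ua\}$ is noetherian.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) $\Rightarrow$ (b). A commutative ring whose prime ideals are finitely
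generated is noetherian (Cohen's theorem, cf. \cite{Mat}, th. 3.4). So
let $P$ be a prime ideal of $B\{\ua\}$. Put $\fp=P\cap B$ and
$K=Qt(B/\fp)$, and let $\tau_n\neq0$ be the image of $t_n$ in
$Qt(B\{\ua\}/P)$. The fields of lemma \ref{extended} are $L_n=K(\tau_n)$.
We distinguish two cases:
\begin{enumerate}
\item[(i)] $\tau_0$ is transcendental over $K$. Then so is every
$\tau_n$, and $L_n=K(\tau_{n+1}^2)$. Thus $[L_{n+1}:L_n]=2$ for all $n$.
\item[(ii)] $\tau_0$ is algebraic over $K$. By lemma \ref{tors} (a),
$\ua$ is not torsion over $L_0$. By proposition \ref{stable},
$[L_{n+1}:L_n]=2$ for all large $n$.
\end{enumerate}
In both cases lemma \ref{extended} gives an $n_0$ such that
$P_{[n]}=P_{[n_0]}B_{[n]}$ for all $n\geq n_0$. So $P=\bigcup_nP_{[n]}$
is generated by $P_{[n_0]}$. As $B_{[n_0]}$ is noetherian, $P$ is
finitely generated.

(b) $\Rightarrow$ (a). Every ideal of $B$ is contracted from $B\{\ua\}$,
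so $B$ is noetherian. Let $\fp\in\Spec(B)$ and $K=Qt(B/\fp)$. The ring
$K\{\ua\}=K\otimes_BB\{\ua\}$ is a localization of a quotient of
$B\{\ua\}$, hence noetherian. By proposition \ref{not-noet}, $\ua$ is not
torsion over $K$.
\end{proof}

Now let $k$ be a field and $q\in k^\times$ an element of infinite order.
We denote by $A_q(k)$ the $k$-algebra generated by $x,y,t$ and their
inverses, subject to
\begin{equation}\label{relations}
xy=qyx,\qquad ty=yt,\qquad tx=(1-y)xt^2.
\end{equation}
Counting the inverses and the equations which define them, this is a
presentation with six generators and nine relations. We also put
$$B(k)=k\big[y^{\pm1},\ (1-q^ny)^{-1}\ (n\in\Z)\big]\subset k(y),$$
$$a_n=1-q^ny,\qquad R(k)=B(k)\{\ua\}.$$
For every field extension $K$ of $k$ we have
$$A_q(k)\otimes_kK=A_q(K),\qquad R(k)\otimes_kK=R(K).$$

The $k$-automorphism $\sigma$ of $B(k)$ given by $\sigma(y)=qy$ satisfies
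$\sigma(a_n)=a_{n+1}$. Setting $\sigma(t_n)=t_{n+1}$, we extend it to
isomorphisms $B(k)_{[n]}\to B(k)_{[n+1]}$. They are compatible with the
inclusions, since $\sigma(a_nt_{n+1}^2)=a_{n+1}t_{n+2}^2=t_{n+1}$. So
they define an automorphism $\sigma$ of $R(k)$.

\begin{proposition}\label{presentation}
There is an isomorphism of $k$-algebras
$A_q(k)\simeq R(k)[x^{\pm1};\sigma]$ which sends $x,y,t$ to $x,y,t_0$.
\end{proposition}

\begin{proof}
In $R(k)[x^{\pm1};\sigma]$ the elements $x,y,t_0$ are units, $xy=qyx$,
$t_0y=yt_0$ and
$$t_0x=(1-y)t_1^2x=(1-y)xt_0^2.$$
This gives a homomorphism $\varphi:A_q(k)\to R(k)[x^{\pm1};\sigma]$.

In $A_q(k)$, consider the units $T_n=x^ntx^{-n}$, $n\in\Z$. We have
$x^nyx^{-n}=q^ny$, and the third relation of (\ref{relations}) reads
$T_0=(1-y)T_1^2$. Conjugating the second and third relations by $x^n$, we
find
$$T_ny=yT_n,\qquad T_n=(1-q^ny)T_{n+1}^2\qquad(n\in\Z).$$
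In particular every $1-q^ny$ is a unit of $A_q(k)$. So there is a
$k$-algebra homomorphism $B(k)\to A_q(k)$ with $y\mapsto y$, and its
image commutes with all the $T_n$. It extends to $B(k)_{[n]}$ by
$t_n\mapsto T_n$. By the displayed equations these extensions are
compatible, and they define $\psi:R(k)\to A_q(k)$.

The equality $x\psi(r)x^{-1}=\psi(\sigma(r))$ holds for $r=y$ and for
$r=t_n$, hence for all $r\in R(k)$. Thus $\psi$ extends to
$R(k)[x^{\pm1};\sigma]$ by $x\mapsto x$. The composite $\psi\varphi$
fixes $x,y,t$, and $\varphi\psi$ fixes $x,y$ and all the $t_n$. Hence
$\varphi$ and $\psi$ are inverse to each other.
\end{proof}

\begin{corollary}\label{criterion2}
Let $k$ be a field and $q\in k^\times$ an element of infinite order. The
following are equivalent:
\begin{enumerate}
\item[(a)] There is no $\gamma\in\overline{k}^{\,\times}\setminus q^\Z$
such that $(1-q^n\gamma)_{n\geq0}$ is torsion over $k(\gamma)$.
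\item[(b)] $R(k)$ is noetherian.
\item[(c)] $A_q(k)$ is noetherian.
\item[(d)] $A_q(k)$ is left noetherian or right noetherian.
\end{enumerate}
\end{corollary}

\begin{proof}
The ring $B(k)$ is a localization of $k[y]$. Its nonzero prime ideals are
the kernels of the maps $B(k)\to k(\gamma)$, $y\mapsto\gamma$, with
$\gamma\in\overline{k}^{\,\times}\setminus q^\Z$. By corollary
\ref{generic}, $\ua$ is not torsion over $Qt(B(k))=k(y)$. So (a) and (b)
are equivalent by theorem \ref{criterion}. In view of proposition
\ref{presentation}, (b) $\Rightarrow$ (c) follows from proposition
\ref{skew}, and (d) $\Rightarrow$ (b) from lemma \ref{degree0}. The
implication (c) $\Rightarrow$ (d) is trivial.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be a number field and $q=2$, or let $k$ be a finite extension of
a rational function field $k_0(q)$, where $k_0$ is any field. Then the
finitely presented $k$-algebra $A=A_q(k)$ has the following properties:
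\begin{enumerate}
\item $A$ is left and right noetherian.
\item If $K$ is an extension of $k$ in which every element is a square,
for instance $K=\overline k$, then $A\otimes_kK$ is neither left nor
right noetherian.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\gamma\in\overline{k}^{\,\times}\setminus q^\Z$, the field
$k(\gamma)$ is a finite extension of $\Q$ (resp. of $k_0(q)$). By
proposition \ref{closed}, condition (a) of corollary \ref{criterion2}
holds. This proves the first assertion.

For the second, take $\gamma=1+q$, which lies in $k^\times\setminus
q^\Z$. Put $c_0=1$ and choose successively $c_{n+1}\in K$ with
$c_{n+1}^2=c_n/(1-q^n\gamma)$. Then (\ref{torsion}) holds with $d=1$, so
$(1-q^n\gamma)_{n\geq0}$ is torsion over $K=K(\gamma)$. We apply
corollary \ref{criterion2} to $A_q(K)=A\otimes_kK$.
\end{proof}

\begin{corollary}\label{fields}
Let $k$ be an infinite finitely generated field, or a finitely generated
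transcendental extension of an arbitrary field. Then there is a finitely
presented noetherian $k$-algebra which is not stably noetherian.
\end{corollary}

\begin{proof}
If $k$ is not a number field, it is finitely generated over a subfield
$k_1$, with a transcendence basis $q_1,\dots,q_r$, $r\geq1$. In theorem
\ref{main} we take $k_0=k_1(q_1,\dots,q_{r-1})$ and $q=q_r$.
\end{proof}

\begin{corollary}\label{simple}
The algebra $A$ of theorem \ref{main} is a simple domain with centre $k$,
and its global dimension is at most $3$.
\end{corollary}

\begin{proof}
Write $B=B(k)$ and $R=R(k)$. We know that $R$ is a noetherian domain and
that $A=R[x^{\pm1};\sigma]$. So $A$ is a domain. The rings $B_{[n]}$ are
localizations of polynomial rings in two variables over $k$. Since Tor
commutes with filtered direct limits, $R$ has weak dimension at most $2$.
Being noetherian, it has global dimension at most $2$, and proposition
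\ref{skew} gives the bound for $A$.

Suppose that $I$ is a nonzero proper ideal of $R$ with $\sigma(I)=I$.
Then $\sigma$ permutes the finitely many minimal primes over $I$, so
there are a prime $P\neq0$ and an $r\geq1$ with $\sigma^r(P)=P$. If
$P\cap B\neq0$, the zeros of $P\cap k[y]$ form a nonempty finite subset
of $\overline{k}^{\,\times}$ which is stable under multiplication by
$q^r$. This is impossible, so $P\cap B=0$.

As $P\neq0$, the images $\tau_n$ of the $t_n$ in $Qt(R/P)$ are then
algebraic over $k(y)$. The automorphism of $Qt(R/P)$ induced by
$\sigma^r$ maps $k(y)$ onto itself and sends $\tau_n$ to $\tau_{n+r}$.
Hence the nondecreasing sequence $[k(y,\tau_n):k(y)]$ is periodic, and so
constant. Thus all the $\tau_n$ lie in $k(y,\tau_0)$, and $\ua$ is
torsion over this field. This contradicts lemma \ref{tors} (a) and
corollary \ref{generic}. Since $\sigma$ has infinite order, $A$ is simple
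by proposition \ref{skew}.

The centre of $A$ is therefore a field. An element $\sum r_ix^i$ which
commutes with $y$ has $r_i=0$ for $i\neq0$, so the centre is a subfield
of $R$ fixed by $\sigma$. If $z\neq0,-1$ is central, then $z$ and $z+1$
are both units of $R$. By the description of these units, $z\in B$.
Finally, the only elements of $k(y)$ fixed by $\sigma$ are the constants.
\end{proof}

\begin{corollary}\label{tensor}
Let $A$ be the algebra of theorem \ref{main} and let
$$K=Qt(R(k))=\bigcup_{n\geq0}k(y,t_n),$$
an increasing union of purely transcendental extensions of $k$. Then none
of the algebras $A\otimes_kK$, $A\otimes_kA$ and $A\otimes_kA^{op}$ is
left or right noetherian.
\end{corollary}

\begin{proof}
Let $\gamma$ and $c_n$ be the elements $y$ and $t_n$ of $K$. Then
$\gamma\in K^\times\setminus q^\Z$ and $c_n=(1-q^n\gamma)c_{n+1}^2$. By
corollary \ref{criterion2}, $A_q(K)$ is neither left nor right
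noetherian, and $R(K)$ is not noetherian. Since $R(K)=R(k)\otimes_kK$ is
a localization of $R(k)\otimes_kR(k)$, the latter ring is not noetherian
either. It is the component of degree zero of the $\Z^2$-graded rings
$A\otimes_kA$ and $A\otimes_kA^{op}$, and lemma \ref{degree0} applies.
\end{proof}

\begin{remark}\label{limits}
Corollary \ref{fields} cannot hold for all fields: by Bell's theorem
\cite{Bell}, it fails when $k$ is uncountable and algebraically closed.
Our construction does not decide whether there is a finitely presented
example over a finite field, or over an algebraically closed field of
finite transcendence degree such as $\overline{\Q}$.
\end{remark}

\end{document}
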